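\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{assertion}{Assertion}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sE}{\mathsf{E}}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\k}{\mathbf{k}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\bj}{\mathbf{j}}
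\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\ahom}{\bar{\mathbf{a}}}
\newcommand{\ba}{\bar a}
\newcommand{\uhom}{u_{\mathrm{hom}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\uL}{\underline{L}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Homogenization at the square root of the contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal exponent in the polynomial bound for the homogenization length of a random elliptic equation, in dimensions $d\geq4$, for coefficient fields with a finite range of dependence and cubic symmetry in law. If the ellipticity ratio is $\Lambda/\lambda$, then the length is at most $(\Lambda/\lambda)^{1/2+o(1)}$. The exponent $1/2$ is attained by periodic composites, so randomness cannot increase it, even at a percolation threshold. The proof is an induction on the ellipticity ratio. Its main step shows that a field whose coarse-grained contrast grows more slowly than the inverse square of the scale has already homogenized. We also show by an example that the symmetry assumption cannot be deleted from the statement.
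\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The homogenization length in high contrast}

Let $\a(\cdot)$ be a stationary random field of $d\times d$ matrices, not necessarily symmetric, such that
\begin{equation}\label{e.UE}
\lambda|e|^2\leq e\cdot\a(x)e
\quad\text{and}\quad
\Lambda^{-1}|e|^2\leq e\cdot\a^{-1}(x)e\,,\qquad\forall x,e\in\R^d.
\end{equation}
On large scales, solutions of $-\nabla\cdot\a\nabla u=f$ are close to solutions of the same equation with a constant matrix $\ahom$. The \emph{homogenization length} $\X$ is the scale beyond which the relative error stays below a given tolerance. We ask how fast $\X$ can grow with the contrast $\Pi:=\Lambda/\lambda$.

The quantitative theory developed for fixed $\Pi$, as in \cite{GO,AS,AKM}, gives bounds which are exponential in a power of $\Pi$. Armstrong and Kuusi \cite{AK} proved that $\X\lesssim\exp(C\log^2(1+\Pi))$. By analogy with correlation lengths near a critical point, they conjectured a power law $\X\lesssim\Pi^\nu$. For fields with a finite range of dependence, the conjecture was recently proved by Armstrong, Kuusi and Loher \cite{AKL}, with an unspecified exponent. This leaves the problem of finding the exponent.

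Periodic media give a lower bound. A good conductor with poorly conducting inclusions does not obey the homogenized equation below the scale $\Pi^{1/2}$; this is the double-porosity effect \cite{ADH,CC}. A random medium has a further way to resist homogenization, since it can be tuned to a critical point and so remain disordered over many scales. We prove that, in dimensions $d\geq4$ and under cubic symmetry, no random medium has a larger exponent than the periodic one.

\subsection{Statement of the main results}

Let $\F(U)$ be the $\sigma$-algebra generated by the restriction of $\a$ to an open set $U$. We consider the following assumptions on the law $\P$ of $\a$.
\begin{itemize}
\item[(P1)] \emph{Stationarity:} $\a(\cdot+z)$ has the same law as $\a$ for each $z\in\Z^d$.
\item[(P2)] \emph{Unit range of dependence:} $\F(U)$ and $\F(V)$ are independent if $\dist(U,V)\geq1$.
\item[(P3)] \emph{Ellipticity:} \eqref{e.UE} holds almost surely.
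\item[(P4)] \emph{Cubic symmetry:} $O^t\a(O\,\cdot)O$ has the same law as $\a$ for each signed permutation matrix $O$.
\end{itemize}
The last of these is the symmetry used in \cite[Section 6]{AK}. It implies that $\ahom=\ba\Id$ for a scalar $\ba>0$. Underlined norms are normalized by volume.

\begin{theoremA}[The square-root law]\label{t.A}
Let $d\geq4$, $\nu>\frac12$ and $\delta\in(0,1]$. There exist $C(\delta,\nu,d)$, $C'(\nu,d)<\infty$ and $\kappa(\nu,d)>0$ with the following property. If $\P$ satisfies \textup{(P1)--(P4)}, then there is a random variable $\X$ with
\begin{equation}\label{e.tail}
\P\bigl[\X>Ct\,\Pi^{\nu}\bigr]\leq\exp(-t)\,,\qquad\forall t\geq1,
\end{equation}
such that the following hold for every $R\geq\X$.
\begin{itemize}
\item \underline{The Dirichlet problem}. Let $f\in L^2(B_R)$ and $g\in W^{1,\infty}(B_R)$. If $u,\uhom\in g+H^1_0(B_R)$ solve $-\nabla\cdot\a\nabla u=f=-\nabla\cdot\ahom\nabla\uhom$, then
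\begin{equation}\label{e.Dir}
\|u-\uhom\|_{\uL^2(B_R)}\leq\delta\bigl(R\|\nabla g\|_{L^\infty(B_R)}+\ba^{-1}R^2\|f\|_{\uL^2(B_R)}\bigr).
\end{equation}
\item \underline{Harmonic approximation}. If $u\in H^1(B_R)$ solves $\nabla\cdot\a\nabla u=0$, then some harmonic function $h$ in $B_{R/2}$ satisfies
\begin{equation}\label{e.harm}
\|u-h\|_{\uL^2(B_{R/2})}\leq\delta\,(R/\X)^{-\kappa}\|u-(u)_{B_R}\|_{\uL^2(B_R)}.
\end{equation}
\item \underline{Large-scale Lipschitz estimate}. For the same $u$,
\begin{equation}\label{e.Lip}
\sup_{r\in[\X,R]}\fint_{B_r}\nabla u\cdot\a\nabla u\leq C'\fint_{B_R}\nabla u\cdot\a\nabla u\,.
\end{equation}
\end{itemize}
\end{theoremA}

The second result shows that $\frac12$ cannot be lowered and that (P4) cannot be deleted.

\begin{theoremA}[Optimality]\label{t.B}
Let $d\geq4$. There is $c(d)>0$ such that, for arbitrarily large $\Pi$, there exist the following fields with values in $\{\Id,\Pi\Id\}$. In both cases $u$ and $\uhom$ solve the Dirichlet problems in $B_R$ with $f=1$ and $g=0$.
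\begin{itemize}
\item[(i)] A periodic field satisfying \textup{(P1)--(P4)} such that $\|u-\uhom\|_{L^2(B_R)}\geq\|\uhom\|_{L^2(B_R)}$ for $R=c\,\Pi^{1/2}$.
\item[(ii)] A random field satisfying \textup{(P1)--(P3)} such that $\|u-\uhom\|_{L^2(B_R)}\geq c\|\uhom\|_{L^2(B_R)}$ for $R=\Pi^{1/2+c}$, with probability at least $\frac12$.
\end{itemize}
\end{theoremA}

Theorem~\ref{t.A} applies to Poisson inclusions and random checkerboards at every volume fraction, including the critical one. At criticality, scaling theory predicts $\X\approx\Pi^{\nu_0/(s+t)}$, where $\nu_0$, $s$ and $t$ are the correlation length, superconductivity and conductivity exponents; see \cite{AK2}. The theorem is thus a rigorous counterpart of the inequality $s+t\geq2\nu_0$. Some restriction on the dimension is to be expected: in the plane $s=t$, and simulations give $t/\nu_0\approx0.983$ \cite{Gra}.

We do not determine the exponent for $d=2$ or $d=3$. The results of \cite{AK,AKL} cover these dimensions, need no symmetry, allow $H^1$ boundary data and have a better tail than \eqref{e.tail}. Also, $\ahom$ is very anisotropic in Theorem~\ref{t.B}(ii). We leave open whether the exponent $\frac12$ survives without (P4) when length is measured, as in \cite{AK}, by the shortest axis of an ellipsoid adapted to $\ahom$.

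\subsection{Overview of the proof of Theorem~\ref{t.A}}

We use the idea of coarse-grained ellipticity from \cite{AK}, but not the main theorems of \cite{AK,AKL}, nor their coarse-grained matrices. Those matrices are defined by boundary value problems. If isolated inclusions of conductivity $\Pi$ meet the faces of a cube of side $R$, then affine boundary data cost about $\Pi/R$ per unit volume, so the matrices need not converge before $R\approx\Pi$. We instead test gradients and fluxes against functions supported inside the domain. The argument has three parts.

\begin{assertion}\label{as.1}
If all fields of contrast $\Pi'\leq\Pi$ have homogenized at scale $r$, then a field of contrast $\Pi$ has coarse-grained contrast at most $C\Pi/\Pi'$ at that scale.
\end{assertion}

This follows by pointwise comparison with a field of lower contrast. In an induction on $\Pi$, it tells us that the coarse-grained contrast is at most $C(R/r)^{1/\nu}$ at every scale $r$ below $R\approx\Pi^\nu$.

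\begin{assertion}\label{as.2}
Let $d\geq4$ and $\alpha<1$. If the coarse-grained contrast is at most $C(R/r)^{2\alpha}$ for all $r\leq R$, then the homogenization error at scale $R$ is at most $CR^{-\gamma}$, for some $\gamma>0$.
\end{assertion}

No scales are given up here, so the exponent is preserved by the induction. The precise statement is Proposition~\ref{p.step}. To explain it, take $R$ as the unit of length and cut the medium into blocks of size $\rho\ll1$, separated by corridors of width $1/R$. The blocks are independent. The corridors have an effect of order $\Pi^{1/2}/(\rho R)$, which is small since $\alpha<1$. By the maximum principle, the influence of a block is controlled by its capacity. This is at most about $\rho^{d-2-2\alpha}$, which is small since $d\geq4$. The Efron--Stein inequality then shows that solutions are nearly deterministic, and the oscillating test function method of Murat and Tartar \cite{MT} turns this into homogenization. The use of variance inequalities in homogenization goes back to \cite{NS,GO}.

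\begin{assertion}
The coarse-grained quantities control solutions, with constants independent of $\Pi$.
\end{assertion}

This is deterministic, and is proved in Sections~\ref{s.cg} and~\ref{s.hom}. Theorem~\ref{t.B} is proved in Section~\ref{s.ex}.

\subsection{Notation}

We write $(u)_U$ for the mean of $u$ on $U$, and set $U_t:=\{x:B_t(x)\subseteq U\}$ and $\D:=\{2^{-n}:n\geq1\}$. We fix an even, nonnegative $\chi\in C_c^\infty(B_1)$ of unit mass, and set $\chi_s:=s^{-d}\chi(\cdot/s)$ and $\eta_s:=\chi_s*\chi_s$.

The subgaussian norm is $\|X\|_{\psi_2}:=\inf\{t>0:\E\exp(X^2/t^2)\leq2\}$. For independent centered variables it satisfies $\|\sum X_i\|_{\psi_2}^2\leq C\sum\|X_i\|_{\psi_2}^2$. A \emph{copy of $\a$ given $U$} is a field $\a'$ such that $\a$ and $\a'$ are conditionally independent and identically distributed given $\F(U)$. Then $\a'$ has law $\P$, agrees with $\a$ in $U$, and
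\begin{equation}\label{e.copy}
\E|F(\a)-F(\a')|^2=2\,\E\bigl|F-\E[F\,|\,\F(U)]\bigr|^2,\qquad\forall F\in L^2(\P).
\end{equation}

\section{Coarse-graining without boundary conditions}\label{s.cg}

\subsection{The double-variable matrix and lowering the contrast}

Let $\s$ and $\k$ be the symmetric and antisymmetric parts of $\a$. As in \cite{AK}, set
\[
\bfA:=\begin{pmatrix}\s+\k^t\s^{-1}\k&-\k^t\s^{-1}\\-\s^{-1}\k&\s^{-1}\end{pmatrix},
\qquad
\bfR:=\begin{pmatrix}0&\Id\\\Id&0\end{pmatrix},
\qquad
|Z|_\bfA^2:=Z\cdot\bfA Z\,.
\]
Block inversion shows that the matrices $\bfA$ of this form are exactly the symmetric positive definite ones with $\bfR\bfA\bfR=\bfA^{-1}$. In particular,
\begin{equation}\label{e.CS}
|Z\cdot\bfR Z'|\leq|Z|_\bfA|Z'|_\bfA\,.
\end{equation}
For a function $u$, let $Z_u:=(\nabla u,\a\nabla u)$ and $Z^*_u:=(\nabla u,-\a^t\nabla u)$. Then
\begin{equation}\label{e.Zu}
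|Z_u|_\bfA^2=|Z^*_u|_\bfA^2=2\nabla u\cdot\s\nabla u
\qquad\text{and}\qquad
Z_u\cdot\bfR Z_w^*=0\,.
\end{equation}

For $K\geq1$, let $\mathscr P(K)$ be the set of laws which satisfy (P1), (P2), (P4) and $\bfA\leq K\Id$. For these laws $\bfA\geq K^{-1}\Id$, and \eqref{e.UE} holds with $(\lambda,\Lambda)=(K^{-1},K)$. Conversely, under (P1)--(P4), the law of $(\lambda\Lambda)^{-1/2}\a$ belongs to $\mathscr P(2\Pi^{1/2})$.

We need two facts from the qualitative theory; see \cite[Chapter 7]{JKO} and \cite[Chapter 10]{AKM}. Let $\langle\cdot\rangle$ denote the expected mean over a period cell. First, for each $e\in\R^d$ there is a solution $u_e$ of $\nabla\cdot\a\nabla u_e=0$ in $\R^d$, with stationary gradient, such that
\begin{equation}\label{e.corr}
\langle Z_{u_e}\rangle=(e,\ba e)\qquad\text{and}\qquad\langle|Z_{u_e}|_\bfA^2\rangle=2\ba|e|^2.
\end{equation}
The same holds for $\a^t$, with the same $\ba$. Second,
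\begin{equation}\label{e.var}
\ba|p|^2+\ba^{-1}|q|^2=\min\,\langle|Z|_\bfA^2\rangle\,,
\end{equation}
where the minimum is over stationary $Z$ with $\langle Z\rangle=(p,q)$ whose first component is curl-free and whose second is divergence-free.

\begin{lemma}[Lowering the contrast]\label{l.lower}
Let $\P\in\mathscr P(K)$ and $1\leq\tilde K\leq K$. There is a field $\tilde\a$, which is a pointwise function of $\a$ and has law in $\mathscr P(\tilde K)$, such that $\tilde\bfA\leq(K/\tilde K)\bfA$. Its homogenized coefficient $\tilde a$ satisfies $\max\{\tilde a/\ba,\ba/\tilde a\}\leq K/\tilde K$.
\end{lemma}
\begin{proof}
Write $\tilde K=K^\theta$ with $\theta\in[0,1]$, and take the matrix power $\tilde\bfA:=\bfA^\theta$. This preserves the identity $\bfR\bfA\bfR=\bfA^{-1}$, so it defines a field $\tilde\a$. It also commutes with conjugation by orthogonal matrices, so (P4) is preserved. The bounds on $\tilde\bfA$ follow from $K^{-1}\Id\leq\bfA\leq K\Id$, and those on $\tilde a$ follow from \eqref{e.var}.
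\end{proof}

\subsection{The coarse-grained constants}

A \emph{pair} in $U$ is a field $Z=(\nabla u,\bj)$ with $u\in H^1(U)$ and $\bj,\nabla\cdot\bj\in L^2(U)$. No relation between $\nabla u$ and $\bj$ is required, so the class of pairs does not depend on $\a$. For $T>0$, set
\[
\cN_T(Z;U):=\int_U\bigl(|Z|_\bfA^2+T|\nabla\cdot\bj|^2\bigr),\qquad\cN:=\cN_1\,.
\]
We measure a scalar or vector field $F$ at scale $r$ by
\[
[F]_{x,r}:=\sup\Bigl\{\Bigl|\int\zeta F\Bigr|\,:\,\zeta=0\text{ outside }B_r(x),\ \|\nabla\zeta\|_{L^\infty(\R^d)}\leq r^{-d-1}\Bigr\}.
\]
For $m,T>0$, let $\sH(x,r;m,T)$ be the least constant such that every pair in $B_{2r}(x)$ satisfies
\[
m[\nabla u]_{x,r}^2+m^{-1}[\bj]_{x,r}^2\leq\sH(x,r;m,T)\,r^{-d}\cN_T(Z;B_{2r}(x))\,.
\]
Informally, the conductivity at scale $r$ lies between $m/\sH$ and $m\sH$, so that $\sH^2$ is a coarse-grained contrast. Clearly
\begin{equation}\label{e.change}
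\sH(x,r;m,T)\leq\max\Bigl\{\frac m{m'},\frac{m'}m\Bigr\}\max\Bigl\{1,\frac{T'}T\Bigr\}\,\sH(x,r;m',T')\,.
\end{equation}
We abbreviate $\sH(x,r):=\sH(x,r;\ba,r^2/\ba)$. The \emph{homogenization error} $\sE(x,r)$ is the least constant such that
\[
\ba^{-1}[(\a-\ba\Id)\nabla u]_{x,r}^2\leq\sE(x,r)\,r^{-d}\cN_{r^2/\ba}(Z_u;B_{2r}(x))
\]
whenever $Z_u$ is a pair in $B_{2r}(x)$. These variables are $\F(B_{2r}(x))$-measurable, and $\sE(x,r)\leq2\sH(x,r)$.

To \emph{normalize at scale $R$} is to replace $\a$ by $\ba^{-1}\a(R\,\cdot)$ and a pair by $(\ba^{1/2}\nabla u,\ba^{-1/2}\bj)(R\,\cdot)$. The new homogenized coefficient is $1$, and the old value of $\sH(x,r;m,T)$ is the new value of $\sH(x/R,r/R;m/\ba,T\ba/R^2)$.

\begin{lemma}[Averaging]\label{l.avg}
Let $1\leq r\leq R/3$, and let $X$ be either $\sE$ or $\sH(\cdot,\cdot\,;m,T)$ with $m,T$ fixed. Then, with $C=C(d)$,
\[
X(x,R)\leq C\sup_z\E X(z,r)+Y,\qquad\text{where}\quad\|Y\|_{\psi_2}\leq C(r/R)^{d/2}\sup_z\|X(z,r)\|_{\psi_2}\,.
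\]
\end{lemma}
\begin{proof}
Writing a test function as $\zeta=\int\zeta\chi_r(\cdot-z)\,dz$ gives $[F]_{x,R}\leq CR^{-d}\int_{B_{R+r}(x)}[F]_{z,r}\,dz$. For these $z$ we have $B_{2r}(z)\subseteq B_{2R}(x)$, so the Cauchy--Schwarz inequality yields
\[
X(x,R)\leq CR^{-d}\int_{B_{R+r}(x)}X(z,r)\,dz\,.
\]
Write this as an integral over $y\in[0,5r)^d$ of a sum over $z\in y+5r\Z^d$. Each sum has at most $C(R/r)^d$ terms, which are independent by (P2).
\end{proof}

\subsection{Multiscale elliptic estimates}\label{ss.multi}

The estimates of this subsection are deterministic. They are versions, for our quantities, of the coarse-grained Poincar\'e and Caccioppoli inequalities of \cite[Section 2]{AK}. Fix $\beta\in(0,1)$, $M\geq1$ and weights $(m_s)_{s\in\D}$ with $\max\{m_s,m_s^{-1}\}\leq Ms^{-\beta}$. Constants depend on $(\beta,M,d)$. For a bounded open set $U$ and a pair $Z$ in $U$, define
\begin{align*}
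\cH(U)&:=1+\sup\bigl\{s^\beta\sH(z,2s;m_s,1)\,:\,s\in\D,\ z\in d^{-1}s\Z^d,\ B_{4s}(z)\subseteq U\bigr\},\\
\|Z\|_{*,U}^2&:=\sup_{s\in\D}\,s^\beta\int_{U_{5s}}\bigl(m_s[\nabla u]_{x,s}^2+m_s^{-1}[\bj]_{x,s}^2\bigr)\,dx\,.
\end{align*}
Moving $x\in U_{5s}$ to the nearest point of $d^{-1}s\Z^d$, we see that
\begin{equation}\label{e.point}
m_s[\nabla u]_{x,s}^2+m_s^{-1}[\bj]_{x,s}^2\leq C\cH(U)s^{-d-\beta}\cN(Z;B_{5s}(x))\,.
\end{equation}
From this and the bound on the weights,
\begin{equation}\label{e.star}
\|Z\|_{*,U}^2\leq C\cH(U)\cN(Z;U)
\qquad\text{and}\qquad
\bigl\|[Z]_{\cdot,s}\bigr\|_{L^2(U_{5s})}\leq Cs^{-\beta}\|Z\|_{*,U}\,.
\end{equation}

\begin{lemma}\label{l.LP}
Let $r\in\D$, and let $Z=(\nabla u,\bj)$ and $Z'=(\nabla u',\bj')$ be pairs in $U$. Let the function $\zeta$ and the vector field $\bg$ be Lipschitz and supported in $U_{6r}$. Then
\begin{gather}
\|u-\eta_r*u\|_{L^2(U_{6r})}+r\|\nabla(\eta_r*u)\|_{L^2(U_{6r})}\leq Cr^{1-\beta}\|Z\|_{*,U}\,,\label{e.LP1}\\
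\Bigl|\int(\zeta-\eta_r*\zeta)Z\Bigr|\leq Cr^{1-\beta}\|\nabla\zeta\|_{L^2}\|Z\|_{*,U}\,,\label{e.LP2}
\end{gather}
and
\begin{equation}\label{e.LP3}
\Bigl|\int u\,\bg\cdot\bj'\Bigr|\leq C\|\bg\|_{W^{1,\infty}}\Bigl(r^{1-\beta}\bigl(\|Z\|_{*,U}+\|u\|_{L^2(U)}\bigr)\|Z'\|_{*,U}+\|u\|_{L^2(U)}\|\chi_r*\bj'\|_{L^2(U_{5r})}\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
Set $\chi_s^\pm:=\chi_{s/2}\pm\chi_s$. Then $\eta_{s/2}-\eta_s=\chi_s^+*\chi_s^-$, and so
\begin{equation}\label{e.tele}
u=\eta_r*u+\sum_{s\in\D,\,s\leq r}\chi_s^+*\chi_s^-*u\,.
\end{equation}
Since $\chi_1^-$ is the divergence of a smooth field supported in $B_1$, we have $|\chi_s^-*u|(x)\leq Cs[\nabla u]_{x,s}$. Now \eqref{e.star} gives \eqref{e.LP1}. For \eqref{e.LP2}, apply \eqref{e.tele} to $\zeta$, move $\chi_s^+$ onto $Z$, and use $\|\chi_s^-*\zeta\|_{L^2}\leq Cs\|\nabla\zeta\|_{L^2}$.

For \eqref{e.LP3}, assume that $\|\bg\|_{W^{1,\infty}}\leq1$ and insert \eqref{e.tele}. The function $\chi_s^+*(\bg\cdot\bj')$ is supported in $U_{5r}$ and bounded by $C[\bj']_{x,s}$. The term of index $s$ is therefore at most
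\[
Cs\int_{U_{5s}}m_s^{1/2}[\nabla u]_{x,s}\cdot m_s^{-1/2}[\bj']_{x,s}\,dx\leq Cs^{1-\beta}\|Z\|_{*,U}\|Z'\|_{*,U}\,.
\]
The remaining term is $\int(\chi_r*u)\,\chi_r*(\bg\cdot\bj')$. To bound it, use $|\chi_r*(\bg\cdot\bj')-\bg\cdot(\chi_r*\bj')|(x)\leq Cr[\bj']_{x,r}$ and \eqref{e.star}.
\end{proof}

The weights cancel in the last display because they are scalars. This is the main use of (P4).

\begin{lemma}\label{l.elliptic}
Let $0<t<t'\leq20$, and let all balls have the same center. If $Z=(\nabla u,\bj)$ is a pair in $B_{t'}$, then
\begin{equation}\label{e.Poin}
\|u-(u)_{B_t}\|_{L^2(B_t)}\leq C(t'-t)^{-1}\|Z\|_{*,B_{t'}}\,.
\end{equation}
If $Z_u$ is a pair in $B_{t'}$, then
\begin{equation}\label{e.Cacc}
\cN(Z_u;B_t)\leq C\Bigl(\frac{\cH(B_{t'})}{t'-t}\Bigr)^{C}\int_{B_{t'}}\bigl(u^2+|\nabla\cdot\a\nabla u|^2\bigr).
\end{equation}
If $\ell\geq24$ and $u\in H^1(B_\ell)$ solves $u-\nabla\cdot\a\nabla u=0$, then
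\begin{equation}\label{e.decay}
\cN(Z_u;B_{\ell/2})\leq C\ell^{-1}\cH(B_\ell)\,\cN(Z_u;B_\ell)\,.
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{e.Poin}, use \eqref{e.LP1} with $r\approx(t'-t)/12$ and the usual Poincar\'e inequality for $\eta_r*u$. The other two estimates start from the identity, for a cutoff function $\zeta$,
\[
\int\zeta\bigl(\nabla u\cdot\s\nabla u+u\,\nabla\cdot\a\nabla u\bigr)=-\int u\,\nabla\zeta\cdot\a\nabla u\,.
\]
Let $I$ be the integral in \eqref{e.Cacc}, let $t\leq t_1<t_2\leq t'$, and put $h:=t_2-t_1$. Take $\zeta=1$ in $B_{t_1}$, supported in $B_{t_1+h/2}$. By \eqref{e.LP3} and \eqref{e.star}, for $r\in\D$ with $r\leq h/12$,
\[
\cN(Z_u;B_{t_1})\leq CI+Ch^{-2}\bigl(r^{1-\beta}\|Z_u\|_{*,B_{t_2}}^2+r^{-\beta}I^{1/2}\|Z_u\|_{*,B_{t_2}}\bigr).
\]
Choose $r^{1-\beta}\approx ch^2/\cH(B_{t'})$ with $c$ small. By \eqref{e.star} and Young's inequality, the right side is at most $\frac12\cN(Z_u;B_{t_2})+C(\cH(B_{t'})/h)^CI$. Iterating along radii with geometrically decreasing gaps gives \eqref{e.Cacc}. For \eqref{e.decay}, take $\zeta=1$ in $B_{\ell/2}$, supported in $B_{3\ell/4}$, with $\|\nabla\zeta\|_{W^{1,\infty}}\leq C/\ell$, and apply \eqref{e.LP3} with $r=\frac12$.
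\end{proof}

\section{Renormalization by induction on the contrast}\label{s.ren}

From now on $d\geq4$. We fix $\alpha\in(\frac12,1)$ and set $\beta:=\frac12(1+\alpha)$. In this section we prove the square-root law for the coarse-grained quantities. Recall that $K$ is comparable to $\Pi^{1/2}$.

\begin{theorem}\label{t.ren}
There exist $C_1(d)$, $A(\alpha,d)$, $C(\alpha,d)<\infty$ and $\gamma(\alpha,d)>0$ such that, for all $K\geq1$, $\P\in\mathscr P(K)$, $R\geq AK^{1/\alpha}$ and $x\in\R^d$,
\begin{equation}\label{e.ren}
\|\sH(x,R)\|_{\psi_2}\leq C_1\qquad\text{and}\qquad\E\,\sE(x,R)\leq CR^{-\gamma}.
\end{equation}
\end{theorem}

The induction step rests on the next proposition, in which it is essential that $C_0$ does not depend on $M$.

\begin{proposition}[One renormalization step]\label{p.step}
Let $M,R\geq1$ and $\P\in\mathscr P(K)$ with $K\leq MR^\alpha$. Suppose that for each $s\in\D$ there is a deterministic $m_s>0$ with
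\begin{equation}\label{e.hyp}
\max\{m_s,m_s^{-1}\}\leq Ms^{-\alpha}
\qquad\text{and}\qquad
\sup_x\bigl\|\sH(x,2sR;m_s\ba,R^2/\ba)\bigr\|_{\psi_2}\leq Ms^{-\alpha}.
\end{equation}
Then, for constants $C_0(d)$, $C(M,\alpha,d)<\infty$ and $\gamma(M,\alpha,d)>0$, and every $x_0\in\R^d$,
\[
\E\,\sH(x_0,R)\leq C_0+CR^{-\gamma}\qquad\text{and}\qquad\E\,\sE(x_0,R)\leq CR^{-\gamma}.
\]
\end{proposition}

\subsection{Reduction to one renormalization step}

\begin{proof}[Proof of Theorem~\ref{t.ren}, assuming Proposition~\ref{p.step}]
If $K=1$, then $\a=\Id$ and $\sH(x,r)\leq C(d)$ for all $r>0$. Let $K>1$, and assume the first bound in \eqref{e.ren} for all contrast parameters up to $\max\{1,K/2\}$. Fix $\P\in\mathscr P(K)$ and $R\geq AK^{1/\alpha}$.

For $r\in(0,R]$, apply Lemma~\ref{l.lower} with $\tilde K:=\max\{1,\frac12K(r/R)^\alpha\}$, and let $a_r$ be the homogenized coefficient of the resulting field. Either $\tilde K=1$ or $r\geq A\tilde K^{1/\alpha}$, so this field satisfies the first bound in \eqref{e.ren} at scale $r$. Since $\tilde\bfA\leq(K/\tilde K)\bfA$ and $K/\tilde K\leq2(R/r)^\alpha$, the original field satisfies
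\begin{equation}\label{e.flow}
\max\Bigl\{\frac{a_r}{\ba},\frac{\ba}{a_r}\Bigr\}\leq2\Bigl(\frac Rr\Bigr)^{\alpha}
\qquad\text{and}\qquad
\bigl\|\sH(x,r;a_r,r^2/a_r)\bigr\|_{\psi_2}\leq2C_1\Bigl(\frac Rr\Bigr)^{\alpha}.
\end{equation}

Let $3\leq N\leq A$. By \eqref{e.flow} and \eqref{e.change}, the hypotheses of Proposition~\ref{p.step} hold at scale $R/N$, with $m_s=a_{2sR/N}/\ba$ and $M=4C_1N^{2\alpha}$. Hence the variables
\[
X(z):=\sH(z,R/N;\ba,R^2/\ba)\leq\sH(z,R/N)
\]
satisfy $\E X(z)\leq C_0+1$, provided that $A$ is large in terms of $(C_1,N,\alpha,d)$. Next, $(R/N)^2/a_{R/N}\leq R^2/\ba$, so \eqref{e.flow} and \eqref{e.change} also give $\|X(z)\|_{\psi_2}\leq4C_1N^{2\alpha}$. By Lemma~\ref{l.avg},
\[
\|\sH(x,R)\|_{\psi_2}\leq C(d)(C_0+1)+C(d)C_1N^{2\alpha-d/2}.
\]
Choose $C_1(d)$ so that the first term is at most $C_1/2$. As $2\alpha<d/2$, we may choose $N(\alpha,d)$ so that the second term is too. We then choose $A$. These choices do not depend on $K$, so the induction closes. Finally, \eqref{e.flow} gives the hypotheses of the proposition at scale $R$ itself, with $M=4C_1$, and this proves the bound on $\sE$.
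\end{proof}

The rest of the section is the proof of Proposition~\ref{p.step}. We normalize at scale $R$ and put $\ep:=1/R$. The field is now $\ep\Z^d$-stationary, with range of dependence $\ep$ and $\ba=1$. We may assume that $\ep$ is small, since otherwise \eqref{e.hyp} with $s=\frac12$ gives the conclusion. The constants $C$ and $\gamma>0$ depend on $(M,\alpha,d)$ and may change from line to line. Balls are centered at $x_0$ unless a center is shown.

Any two realizations $\a,\a'$ of the normalized field satisfy
\begin{equation}\label{e.crude}
\bfA\leq K^2\bfA'\qquad\text{and}\qquad|\a e|^2\leq K^2\,e\cdot\s e\,,\qquad\text{where}\quad K\ep\leq M\ep^{1-\alpha}.
\end{equation}
We use Section~\ref{ss.multi} with the weights in \eqref{e.hyp}. As $\beta>\alpha$, a union bound gives, for $\ell,\tau\geq1$,
\begin{equation}\label{e.Htail}
\P[\cH(B_\ell)>1+\tau]\leq C\sum_{s\in\D}(\ell/s)^d\exp\bigl(-M^{-2}\tau^2s^{-2(\beta-\alpha)}\bigr)\leq C\ell^d\exp(-\tau^2/C)\,.
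\end{equation}

\subsection{Concentration of bounded solutions}

We first construct a cutoff function of small energy. Since $\a$ is not symmetric, it comes with a divergence-free companion.

\begin{lemma}[Capacity of a ball]\label{l.cap}
Let $\rho\in\D$ and $V:=B_{20\rho}(x)\setminus\overline B_\rho(x)$. There exist $\theta\in H^1(\R^d)$, equal to $1$ in $B_\rho(x)$ and to $0$ outside $B_{20\rho}(x)$, and $\bh\in L^2(V;\R^d)$ orthogonal to $\nabla H^1(V)$, such that $W:=(\nabla\theta,\bh)$ satisfies
\[
\int_V|W|_\bfA^2\leq C\cH(V)\rho^{d-2-2\beta}
\qquad\text{and}\qquad
\int\theta^2\leq C\cH(B_{30\rho}(x))\int_V|W|_\bfA^2\,.
\]
\end{lemma}
\begin{proof}
Let $\theta_0$ be a standard smooth cutoff, equal to $1$ in $B_{8\rho}(x)$ and supported in $B_{12\rho}(x)$. For any pair $Z$ in $V$ with $\nabla\cdot\bj=0$, \eqref{e.star} gives
\[
\Bigl|\int\nabla\theta_0\cdot\bj\Bigr|=\Bigl|\int\chi_\rho*(\nabla\theta_0\cdot\bj)\Bigr|\leq\frac C\rho\int_{V_{5\rho}}[\bj]_{y,\rho}\,dy\leq C\rho^{\frac d2-1-\beta}\Bigl(\cH(V)\int_V|Z|_\bfA^2\Bigr)^{1/2}.
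\]
These pairs form a Hilbert space, so the functional is represented as $Z\mapsto\int_VZ_0\cdot\bfA Z$. Put $W=(\mathbf p,\bh):=\bfR\bfA Z_0$. Then $|W|_\bfA=|Z_0|_\bfA$, which gives the first estimate, and for all such pairs
\[
\int_V(\mathbf p\cdot\bj+\bh\cdot\nabla u)=\int_V\nabla\theta_0\cdot\bj\,.
\]
Thus $\bh$ is orthogonal to gradients, and $\mathbf p-\nabla\theta_0$ is orthogonal to divergence-free fields. The latter means that $\mathbf p=\nabla\theta$ for some $\theta\in\theta_0+H^1_0(V)$. Extended by zero, $W$ is a pair in $B_{30\rho}(x)$ with $\nabla\cdot\bh=0$. The second estimate follows from \eqref{e.LP1} with $r=\rho$, from \eqref{e.star}, and from the Poincar\'e inequality for the compactly supported function $\eta_\rho*\theta$.
\end{proof}

\begin{lemma}[Variance estimate]\label{l.var}
Let $\ell\geq30$, let $f$ and $\varphi$ be deterministic with $|f|,|\varphi|\leq1$, and let $u\in H^1_0(B_\ell)$ solve $u-\nabla\cdot\a\nabla u=f$. Then $F(\a):=\int\varphi u$ satisfies $\var F\leq C\ell^{3d}\ep^\gamma$.
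\end{lemma}
\begin{proof}
Let $w\in H^1_0(B_\ell)$ solve $w-\nabla\cdot\a^t\nabla w=\varphi$, and extend $u$ and $w$ by zero. The maximum principle gives $|u|,|w|\leq1$. The energy density $\mathsf e:=\nabla u\cdot\s\nabla u+\nabla w\cdot\s\nabla w$ has integral at most $2|B_\ell|$.

Let $\a'$ be another realization, with solution $u'$. Test the equation for $u'$ with $\theta w$ and the equation for $w$ with $\theta u'$, where $\theta$ is Lipschitz, and subtract:
\begin{equation}\label{e.Green}
\int\theta\,\nabla w\cdot(\a'-\a)\nabla u'=\int\theta(wf-u'\varphi)-\int\nabla\theta\cdot\bigl(w\,\a'\nabla u'-u'\a^t\nabla w\bigr).
\end{equation}
Taking $\theta=1$ and $\a'=\a$ shows that $F(\a)=\int wf$. So, for $\theta=1$, both sides equal $F(\a)-F(\a')$.

\emph{Step 1. The corridors.} Choose $\rho\in\D$ with $\rho\approx\ep^{(1-\alpha)/(d+2)}$. Take a grid of closed cubes of side $\rho/d$, and keep the $n\leq C(\ell/\rho)^d$ cubes which meet $B_\ell$. In each such cube $\widehat Q$, let the \emph{block} $Q$ be the concentric open cube of side $\rho/d-2\ep$. Let $S$ be the part of $B_\ell$ outside the blocks. By averaging over translations, we find a deterministic position of the grid for which $\E\int_S\mathsf e\leq C\ell^d\ep/\rho$.

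Let $\tilde F$ be the conditional expectation of $F$ given the blocks, and let $\a'$ be a copy of $\a$ given their union. By \eqref{e.CS}, \eqref{e.Zu} and \eqref{e.crude},
\[
|\nabla w\cdot(\a'-\a)\nabla u'|=|Z_w^*\cdot\bfR(\nabla u',\a'\nabla u')|\leq K(\nabla w\cdot\s\nabla w+\nabla u'\cdot\s'\nabla u')\,.
\]
The left side vanishes outside $S$, so $\E|F(\a)-F(\a')|\leq K\,\E\int_S\mathsf e$. Since $|F|\leq|B_\ell|$, \eqref{e.copy} gives
\begin{equation}\label{e.corridor}
\E|F-\tilde F|^2\leq C\ell^{2d}\ep^{1-\alpha}\rho^{-1}.
\end{equation}

\emph{Step 2. A single block.} Let $\a'=\a^Q$ be a copy of $\a$ given $\R^d\setminus\widehat Q$. Apply Lemma~\ref{l.cap} to $\a$ at the center of $Q$, and call the annulus $V_Q$. Then $\a'=\a$ in $V_Q$, and $\theta=1$ wherever $\a'\neq\a$. By approximation in $\theta_0+H^1_0(V_Q)$, we may use this $\theta$ in \eqref{e.Green}, and the left side is still $F(\a)-F(\a')$. Since $u'w\in H^1(V_Q)$, we have $\int\bh\cdot\nabla(u'w)=0$. Therefore
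\[
F(\a)-F(\a')=\int\theta(wf-u'\varphi)-\int_{V_Q}\bigl(w\,W\cdot\bfR Z_{u'}+u'\,W\cdot\bfR Z_w^*\bigr).
\]
Using $|u'|,|w|\leq1$, \eqref{e.CS} and the lemma, we get
\[
|F(\a)-F(\a')|^2\leq C\rho^{d-2-2\beta}\,\cH(V_Q)\Bigl(\rho^d\cH(B_{2\ell})+\int_{V_Q}(\mathsf e+\mathsf e')\Bigr).
\]
The fields $\a$ and $\a'$ have the same law and the same value of $\cH(V_Q)$, so we may replace $\mathsf e'$ by $\mathsf e$ after taking expectations. The sets $V_Q$ have bounded overlap, and so \eqref{e.Htail} yields
\begin{equation}\label{e.block}
\sum_Q\E|F(\a)-F(\a^Q)|^2\leq C\rho^{d-2-2\beta}\ell^d\,\E\bigl[\cH(B_{2\ell})^2\bigr]\leq C\ell^{2d}\rho^{d-2-2\beta}.
\end{equation}

\emph{Step 3. Conclusion.} By (P2), the restrictions of $\a$ to the blocks are independent. Also by (P2), $\a^Q|_Q$ is a copy of $\a|_Q$ independent of $\a$, while $\a^Q=\a$ on the other blocks. The Efron--Stein inequality \cite{ES,Ste} therefore gives $\var\tilde F\leq\frac12\sum_Q\E|\tilde F(\a)-\tilde F(\a^Q)|^2$. Replacing $\tilde F$ by $F$ throughout, and using \eqref{e.corridor} and \eqref{e.block}, we obtain
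\[
\var F\leq Cn\,\E|F-\tilde F|^2+C\sum_Q\E|F(\a)-F(\a^Q)|^2\leq C\ell^{3d}\bigl(\rho+\rho^{d-2-2\beta}\bigr).
\]
This proves the lemma, because $d\geq4$ and $\beta<1$.
\end{proof}

\subsection{The response to a plane wave}

Fix $k\in\{1,\dots,d\}$, put $f(x):=\exp(ix_k)$, and let $v$ be the unique bounded solution of
\[
v-\nabla\cdot\a\nabla v=f\quad\text{in }\R^d.
\]
Our estimates extend to complex functions by taking real and imaginary parts. We have $|v|\leq1$. By uniqueness, $v/f$ and $Z_v/f$ are stationary, and testing the equation with $\overline v$ gives
\begin{equation}\label{e.venergy}
\langle|Z_v|_\bfA^2\rangle\leq2\,.
\end{equation}
By \eqref{e.Cacc}, \eqref{e.star} and \eqref{e.Htail}, each moment of $\cN(Z_v;B_{10})$ and of $\|Z_v\|_{*,B_{10}}$ is bounded uniformly in $\ep$.

\begin{lemma}\label{l.wave}
There is a deterministic $\omega\in\mathbb C$, with $|\omega|\leq1$, such that
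\[
\psi:=v-\omega f\qquad\text{and}\qquad\bq:=\a\nabla v-i(1-\omega)fe_k
\]
satisfy $\nabla\cdot\bq=\psi$ and, for every $r\in\D$,
\[
\E\|\psi\|_{L^2(B_5)}^2\leq C\ep^\gamma\qquad\text{and}\qquad\E\|\chi_r*\bq\|_{L^2(B_2)}^2\leq Cr^{-2d-2}\ep^\gamma.
\]
\end{lemma}
\begin{proof}
\emph{Step 1. The means.} Let $\omega:=\langle v/f\rangle$ and $J:=\langle\a\nabla v/f\rangle$. By the reflections in (P4), $J$ is parallel to $e_k$. Averaging the equation gives $\omega-iJ_k=1$, so $J=i(1-\omega)e_k$. Thus $\E\psi$ and $\E\bq$ are equal to $f$ times $\ep\Z^d$-periodic functions of mean zero. The mean squares of these functions are at most $CK^2$, by \eqref{e.crude} and \eqref{e.venergy}. Hence, for every Lipschitz $\varphi$ supported in $B_6$,
\begin{equation}\label{e.means}
\Bigl|\E\int\varphi\psi\Bigr|+\Bigl|\E\int\varphi\bq\Bigr|\leq CK\ep\|\nabla\varphi\|_{L^\infty}\leq C\ep^{1-\alpha}\|\nabla\varphi\|_{L^\infty}\,.
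\end{equation}
The identity $\nabla\cdot\bq=\psi$ follows from the equation.

\emph{Step 2. The potential.} Let $\ell$ be large, and let $v_\ell\in H^1_0(B_\ell)$ solve the same equation as $v$. Then $h:=v-v_\ell$ solves the homogeneous equation, with $|h|\leq2$ and $\E\,\cN(Z_h;B_\ell)\leq C\ell^d$. On the event $\cH(B_\ell)\leq\ell^{1/2}$, apply \eqref{e.decay} a total of $2d+2$ times. Off this event, use \eqref{e.Htail}. We find that $\E\int_{B_6}|h|^2\leq C/\ell$. With Lemma~\ref{l.var}, this gives, for $x\in B_5$ and $s\in\D$,
\[
\var[(\eta_s*v)(x)]\leq Cs^{-2d}\bigl(\ell^{3d}\ep^\gamma+\ell^{-1}\bigr).
\]
Take $1/\ell$ to be a small power of $\ep$. By \eqref{e.means} and \eqref{e.LP1},
\[
\E\|\psi\|^2_{L^2(B_5)}\leq2\,\E\|\eta_s*\psi\|^2_{L^2(B_5)}+Cs^{2-2\beta}\leq Cs^{-2d-2}\ep^\gamma+Cs^{2-2\beta}.
\]
Taking $s$ to be a small power of $\ep$ proves the first estimate.

\emph{Step 3. The flux.} We show that the flux is nearly a local function of $\a$. Let $\varphi$ be supported in $B_3$ with $\|\nabla\varphi\|_{L^\infty}\leq1$, and let $t\in\D\cap[\ep,\frac18]$. Use a partition of unity to write $\varphi=\sum_y\varphi_y$, over $y\in d^{-1}t\Z^d\cap B_{3+t}$, with $\varphi_y$ supported in $B_t(y)$ and $|\nabla\varphi_y|\leq C/t$. Put
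\[
G_y:=\int\varphi_y\,\a\nabla v\qquad\text{and}\qquad\tilde G_y:=\E[G_y\,|\,\F(B_{10t}(y))]\,.
\]
By \eqref{e.point}, $|G_y|^2\leq C\cH(B_{10})t^{d-2\beta}\cN(Z_v;B_{5t}(y))$. Each $\tilde G_y$ is independent of all but boundedly many of the others, so
\[
\var\sum_y\tilde G_y\leq C\sum_y\E|G_y|^2\leq Ct^{d-2\beta}.
\]
Now let $\a'$ be a copy of $\a$ given $B_{10t}(y)$. In this ball, $v-v'=\psi-\psi'$ solves the homogeneous equation. By \eqref{e.point} and \eqref{e.Cacc},
\[
|G_y(\a)-G_y(\a')|^2\leq C\bigl(\cH(B_{10})/t\bigr)^C\|\psi-\psi'\|_{L^2(B_5)}^2\,.
\]
Since $|\psi-\psi'|\leq2$, H\"older's inequality, Step 2 and \eqref{e.copy} give $\E|G_y-\tilde G_y|^2\leq Ct^{-C}\ep^\gamma$. Taking $t$ to be a small power of $\ep$, we conclude that $\var\int\varphi\bq\leq C\ep^\gamma$. Apply this and \eqref{e.means} to a multiple of $\chi_r(x-\cdot)$, and integrate over $x\in B_2$.
\end{proof}

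\subsection{Proof of the renormalization step}

\begin{proof}[Proof of Proposition~\ref{p.step}]
Let $Z=(\nabla u,\bj)$ be a pair in $B_2$ with $\cN(Z;B_2)\leq1$ and $(u)_{B_{3/2}}=0$. Let $\zeta$ be a test function in the definition of $[\cdot]_{x_0,1}$. By \eqref{e.star} and \eqref{e.Poin},
\begin{equation}\label{e.apriori}
\|Z\|_{*,B_2}+\|u\|_{L^2(B_{3/2})}+[Z]_{x_0,1}\leq C\cH(B_2)^{1/2}.
\end{equation}
We write $Y$ for random variables, not depending on $Z$ or $\zeta$, such that $\E Y^2\leq C\ep^\gamma$.

\emph{Step 1. Testing with the plane wave.} Let $r\leq t\leq\frac1{16}$ belong to $\D$, and set $\xi:=(\eta_t*\zeta)/f$. Then $|\xi|\leq1$ and $\|\nabla\xi\|_{W^{1,\infty}}\leq C/t$. Decompose
\[
Z_v=if\bigl(\omega e_k,(1-\omega)e_k\bigr)+Z',\qquad Z':=(\nabla\psi,\bq)\,.
\]
Each moment of $\|Z'\|_{*,B_{10}}$ is bounded. Integrating by parts,
\[
\int\xi\,Z\cdot\bfR Z'=-\int u\,\nabla\xi\cdot\bq-\int\psi\,\nabla\xi\cdot\bj-\int\xi\psi\,(u+\nabla\cdot\bj)\,.
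\]
By \eqref{e.LP3} in $B_{3/2}$ and \eqref{e.apriori}, this is bounded in absolute value by
\[
C\cH(B_2)^{1/2}t^{-1}\bigl(r^{1-\beta}\|Z'\|_{*,B_2}+\|\chi_r*\bq\|_{L^2(B_2)}+r^{-\beta}\|\psi\|_{L^2(B_2)}\bigr).
\]
Take $t\approx r^{(1-\beta)/2}$, and take $r$ to be a small power of $\ep$. By Lemma~\ref{l.wave}, the moment bounds and H\"older's inequality, the last expression is of the form $Y$. By \eqref{e.LP2}, so is the error in replacing $\int(\eta_t*\zeta)Z$ by $\int\zeta Z$. We have shown that
\begin{equation}\label{e.plus}
\bigl[(1-\omega)\partial_ku+\omega\bj_k\bigr]_{x_0,1}\leq\int_{B_2}|Z\cdot\bfR Z_v|+Y.
\end{equation}
Replacing $\a$ by $\a^t$ and $\bj$ by $-\bj$ leaves $|Z|_\bfA$ unchanged, and hence preserves the hypotheses of the proposition. With $v^*$ and $\omega^*$ the objects associated with $\a^t$, we therefore also have
\begin{equation}\label{e.minus}
\bigl[(1-\omega^*)\partial_ku-\omega^*\bj_k\bigr]_{x_0,1}\leq\int_{B_2}|Z\cdot\bfR Z^*_{v^*}|+Y.
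\end{equation}

\emph{Step 2. The values of $\omega$ and $\omega^*$.} Apply \eqref{e.minus} to a multiple of the corrector $Z_{u_{e_k}}$. The integral on the right vanishes by \eqref{e.Zu}. Choose a deterministic $\zeta\geq0$, with $\int\zeta\geq c(d)$, which is a convolution with the normalized indicator function of $[0,\ep]^d$. Then $\E\int\zeta F=\langle F\rangle\int\zeta$ for every stationary $F$. By \eqref{e.corr},
\[
|1-2\omega^*|\leq C\,\E\bigl[Y\cN(Z_{u_{e_k}};B_2)^{1/2}\bigr]\leq C\ep^\gamma.
\]
Exchanging $\a$ and $\a^t$ gives $|1-2\omega|\leq C\ep^\gamma$.

\emph{Step 3. Conclusion.} By Step 2 and \eqref{e.apriori}, we may replace $\omega$ and $\omega^*$ by $\frac12$ in \eqref{e.plus} and \eqref{e.minus}. For $Z=Z_u$, the second inequality becomes $[e_k\cdot(\a-\Id)\nabla u]_{x_0,1}\leq Y$. Summing over $k$ gives $\E\,\sE(x_0,1)\leq C\ep^\gamma$. For general $Z$, the two inequalities and \eqref{e.CS} give
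\[
[\partial_ku]_{x_0,1}^2+[\bj_k]_{x_0,1}^2\leq8\int_{B_2}\bigl(|Z_v|_\bfA^2+|Z^*_{v^*}|_\bfA^2\bigr)+Y^2.
\]
By \eqref{e.venergy}, the expectation of the integral is bounded by a constant depending only on $d$. Summing over $k$ gives $\E\,\sH(x_0,1)\leq C_0(d)+C\ep^\gamma$.
\end{proof}

\section{Quantitative homogenization}\label{s.hom}

We now pass from $\sH$ and $\sE$ to solutions. The first two lemmas are deterministic, and concern a uniformly elliptic field which has been normalized so that $\ba=1$.

\subsection{Interior approximation}

For a fixed $p\geq1$, we say that $\a$ is \emph{$\sigma$-good} if the following holds. Whenever $B_{2t}(x)\subseteq B_4$, $u\in H^1(B_{2t}(x))$ and $f:=-\nabla\cdot\a\nabla u\in L^2$, there is a solution $h$ of $-\Delta h=f$ in $B_t(x)$ with
\begin{equation}\label{e.good}
\|u-h\|_{L^2(B_t(x))}\leq\sigma t^{-p}\bigl(\|u\|_{L^2(B_{2t}(x))}+\|f\|_{L^2(B_{2t}(x))}\bigr).
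\end{equation}

\begin{lemma}\label{l.interior}
In the setting of Section~\ref{ss.multi}, suppose that $\cH(B_4)\leq M$. Suppose also that, for some $r\in\D$, we have $\sE(z,2r)\leq r^2$ for all $z\in d^{-1}r\Z^d\cap B_4$. Then $\a$ is $Cr^{1-\beta}$-good, where $C$ and $p$ depend only on $(\beta,M,d)$.
\end{lemma}
\begin{proof}
Normalize the bracket in \eqref{e.good} to be $1$. If $t\leq12r$, take $h\in H^1_0(B_t(x))$. Otherwise, note that $\cN(Z_u;B_{3t/2}(x))\leq Ct^{-C}$ by \eqref{e.Cacc}, and that
\[
-\Delta(\eta_r*u)=\eta_r*f+\nabla\cdot\bigl(\eta_r*((\a-\Id)\nabla u)\bigr)\quad\text{in }B_t(x)\,.
\]
By the bound on $\sE$, the field under the divergence has norm at most $Crt^{-C}$ in $L^2(B_t(x))$. Also $\|f-\eta_r*f\|_{H^{-1}(B_t(x))}\leq Cr$. The solution $h\in\eta_r*u+H^1_0(B_t(x))$ of $-\Delta h=f$ is therefore within $Crt^{-C}$ of $\eta_r*u$ in $L^2$. We conclude by \eqref{e.LP1} and \eqref{e.star}.
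\end{proof}

\subsection{The Dirichlet problem}

Our quantities contain no information about boundary layers. We supply it by the maximum principle.

\begin{lemma}\label{l.Dir}
For each $\delta>0$ there is $\sigma_0(\delta,p,d)>0$ such that \eqref{e.Dir} holds, with $R=\ba=1$, for every uniformly elliptic $\sigma_0$-good field.
\end{lemma}
\begin{proof}
Suppose that the estimate fails for $\sigma_n$-good fields $\a_n$, with $\sigma_n\to0$. By linearity, we may assume that it fails either with $g=0$ or with $f=0$. We pass to subsequences without comment. By \eqref{e.good} and interior estimates for the Laplacian, we have the following property:
\begin{itemize}
\item[$(\star)$] If $w_n$ is bounded in $L^2(V)$, where $V\subseteq B_4$ is open, and $-\nabla\cdot\a_n\nabla w_n\rightharpoonup F$ in $L^2(V)$, then $w_n$ converges in $L^2_{\mathrm{loc}}(V)$ to a solution of $-\Delta w=F$.
\end{itemize}

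\emph{Step 1. Subsolutions.} Let $V\subseteq B_4$ be a ball, and let $v_n\in H^1(V)$ be nonnegative with $-\nabla\cdot\a_n\nabla v_n\leq F_n$. Suppose that $v_n\rightharpoonup v$ and $F_n\rightharpoonup F$ in $L^2(V)$. Suppose also that either $v_n\in H^1_0(V)$, or else $F_n=0$ and $v_n\leq C$. We claim that $v_n^2$ is locally uniformly integrable and that $v\in H^1_{\mathrm{loc}}(V)$.

For $\mu\geq1$, let $w_n\in v_n+H^1_0(V)$ solve $\mu w_n-\nabla\cdot\a_n\nabla w_n=\mu v_n+F_n$. Then $w_n\geq v_n$ by comparison, and $w_n$ is bounded in $L^2(V)$ uniformly in $n$ and $\mu$. By $(\star)$, $w_n$ converges in $L^2_{\mathrm{loc}}$, which proves the uniform integrability. The limit $w^\mu\geq v$ satisfies
\[
-\Delta w^\mu=\mu(v-w^\mu)+F\leq F.
\]
The equation shows that $w^\mu\to v$ in distributions as $\mu\to\infty$, so $-\Delta v\leq F$. Since $v\geq0$, the classical Caccioppoli inequality for mollifications of $v$ gives $v\in H^1_{\mathrm{loc}}(V)$.

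\emph{Step 2. The case $g=0$.} Let $u_n$ and $h_n$ be the solutions for $\a_n$ and $\Id$. Normalize so that $\|u_n\|+\|f_n\|=1$, where the norms are in $L^2(B_1)$. Then $f_n\rightharpoonup f$ and $h_n\to h$ in $L^2(B_1)$, and $u_n\to u$ in $L^2_{\mathrm{loc}}(B_1)$ with $u-h$ harmonic. Apply Step 1 in $B_2$ to the zero extensions of $|u_n|$ and $|f_n|$. It shows that $u_n\to u$ in $L^2(B_1)$, and that $|u|\mathbf 1_{B_1}\in H^1_{\mathrm{loc}}(B_2)$. Hence $\|u-h\|_{L^2(\partial B_t)}\to0$ as $t\uparrow1$, and so $u=h$. Now $\delta\|f_n\|\leq\|u_n-h_n\|\to0$. This forces $h_n\to0$ and $u_n\to0$, contrary to the normalization.

\emph{Step 3. The case $f=0$.} We may assume that $g_n(0)=0$, $\|\nabla g_n\|_{L^\infty}=1$ and $g_n\to g$ uniformly. Then $|u_n|\leq1$, so $u_n$ converges in $L^2(B_1)$ to a harmonic function $u$. For $y\in\partial B_1$ and $\tau\in(0,1)$, apply Step 1 in $B_\tau(y)$ to the zero extensions of $(\pm(u_n-g(y))-2\tau)_+$, with $n$ large. Their limits belong to $H^1_{\mathrm{loc}}$ and vanish outside $B_1$. Covering $\partial B_1$ and letting $\tau\to0$, we find that $u(t\,\cdot)\to g$ in $L^2(\partial B_1)$ as $t\uparrow1$. Thus $u$ is the harmonic extension of $g$, which is a contradiction.
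\end{proof}

\subsection{Proof of Theorem~\ref{t.A}}

We may assume that $\nu<1$ and, after multiplying $\a$ by a constant, that $\P\in\mathscr P(K)$ with $K=2\Pi^{1/2}$. Apply Theorem~\ref{t.ren} with $\alpha:=1/(2\nu)$, and set $L:=AK^{1/\alpha}\leq C\Pi^\nu$. We may take $\gamma\leq1$.

\emph{Step 1. A good event at each scale.} Let $t\geq1$ and normalize at scale $tL$. For $s\in\D$, let $m_s:=1$ if $2st\geq1$. Otherwise let $m_s:=a_{2stL}/\ba$, as in \eqref{e.flow} with $R=L$. Then $\max\{m_s,m_s^{-1}\}\leq2s^{-\alpha}$. We claim that, for all $s$ and $z$,
\[
\sH(z,2s;m_s,1)\leq C+Y_{s,z}\,,\qquad\text{where}\quad\|Y_{s,z}\|_{\psi_2}\leq C(st)^{-\alpha}.
\]
For $2st<3$ this follows from \eqref{e.flow}, \eqref{e.ren} and \eqref{e.change}. For $2st\geq3$ it follows from Lemma~\ref{l.avg}, applied from the original scale $L$. A union bound as in \eqref{e.Htail} now gives $\P[\cH(B_4)>C]\leq C\exp(-t^{2\alpha}/C)$.

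Next, choose $r\in\D$ with $r\approx t^{-\gamma/10}$. For large $t$, we apply Lemma~\ref{l.avg} from the original scale $t^{1/4}L$, and use \eqref{e.ren}, to get
\[
\sE(z,2r)\leq Ct^{-\gamma/4}+Y_z\,,\qquad\text{where}\quad\|Y_z\|_{\psi_2}\leq C(rt^{3/4})^{-2}.
\]
Thus $\P[\sE(z,2r)>r^2]\leq2\exp(-t^2/C)$ for large $t$. After a union bound, the hypotheses of Lemma~\ref{l.interior} hold on an event $G_t$ with $\P[G_t^c]\leq C\exp(-t/C)$.

\emph{Step 2. The scale $\X$.} Set $\kappa:=\gamma(1-\beta)/10$. On $G_t$, the field normalized at any scale $R\in[tL/2,tL]$ is $Ct^{-\kappa}$-good. Fix a large $n_0(\delta,\nu,d)$, and let $\X:=2^nL$, where $n\geq n_0$ is the least integer such that $G_{2^j}$ holds for every $j\geq n$. A union bound gives \eqref{e.tail}. For $n_0$ large, Lemma~\ref{l.Dir} gives \eqref{e.Dir}, and \eqref{e.good} gives \eqref{e.harm}.

\emph{Step 3. Regularity.} Let $\nabla\cdot\a\nabla u=0$ in $B_R$, and put $D(r):=r^{-1}\|u-(u)_{B_r}\|_{\uL^2(B_r)}$. We use the Campanato iteration of \cite{AL,AS}, in the form given in \cite[Chapter 3]{AKM}. It states that any function which satisfies \eqref{e.harm} at all radii in $[\X,R']$ has $D(r)\leq C(\kappa,d)D(R')$ for $r\in[\X,R']$. On the good events, \eqref{e.Poin} and \eqref{e.Cacc} hold with $\cH\leq C$ at all scales above $\X$. So, for $r\in[\X,R/4]$,
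\[
\fint_{B_r}\nabla u\cdot\a\nabla u\leq C\ba D(2r)^2\leq C\ba D(R/2)^2\leq C\fint_{B_R}\nabla u\cdot\a\nabla u\,.
\]
The range $r\geq R/4$ is trivial. This proves \eqref{e.Lip}. \qed

\section{Examples}\label{s.ex}

\subsection{A periodic composite}

\begin{proof}[Proof of Theorem~\ref{t.B}(i)]
Let $\a=\Id$ on $\Z^d+(-\frac14,\frac14)^d$ and $\a=\Pi\Id$ elsewhere. The good conductor contains straight channels, so $\ba\geq c\Pi$ and $0\leq\uhom\leq CR^2/\Pi$. On the other hand, $\int u\geq\int(2\varphi-\nabla\varphi\cdot\a\nabla\varphi)$ for all $\varphi\in H^1_0(B_R)$. Taking for $\varphi$ a small bump in each inclusion gives $(u)_{B_R}\geq c$ for $R\geq C$. The claim follows.
\end{proof}

\subsection{An anisotropic field with a longer homogenization length}

Parallel wires of conductivity $\Pi$ exchange current over a length $\Pi^{1/2}$, so independent breaks matter little if they are much farther apart than this. If the wires break together, in bundles of width $w$, then the exchange length becomes $w\Pi^{1/2}$. Such coordination seems to violate (P2). We hide it by encoding each break as the parity of many random bits, which the wire computes by Shannon's parity circuit \cite{Sha}.

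\begin{proof}[Proof of Theorem~\ref{t.B}(ii)]
Let $w$ be a large integer. With an integer $C_2(d)\geq d+1$ to be chosen, set
\[
\varrho:=w^{-C_2},\qquad\ell:=(w/\varrho)^{d-1},\qquad\Pi:=(w\ell)^2,\qquad L_1:=w^{3/2}\ell,\qquad L_2:=w^2\ell\,.
\]
Write sites as $z=(t,y)\in\Z\times\Z^{d-1}$, and let $P_n:=\{0\}\times\{-n,\dots,n\}^{d-1}$.

\emph{Step 1. The network.} A \emph{switch} has two inputs and two outputs, indexed by $\Z/2\Z$, and a bit $b$. It joins input $i$ to output $i+b$ by an edge. In a \emph{chain} of switches, the outputs of each are joined to the corresponding inputs of the next. A chain consists of two disjoint paths, and it joins its input $0$ to its output $0$ exactly when the sum of its bits is even.

At each site $z$ place one \emph{thick} switch. Attach to $z$ also a \emph{detour}, which is a chain of \emph{thin} switches, one at each step of a fixed closed lattice walk from $z$. The walk stays in $z+P_{2w}$, visits every site of this set, and has length at most $Cw^{d-1}$.

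Independently, declare each site a \emph{joint} with probability $1/\ell$ and a \emph{center} with probability $w^{1-d}/L_1$. If $z$ is not a joint, connect the outputs of the thick switch at $z-e_1$ to the inputs of the one at $z$ by thick edges, and leave the detour of $z$ unconnected. If $z$ is a joint, use thin edges to connect output $0$ at $z-e_1$ to input $0$ of the detour of $z$, and the outputs of this detour to the inputs at $z$.

A \emph{segment} is a set $I=\{z_0,z_0+e_1,\dots,z_1-e_1\}$, where $z_0$ and $z_1$ are consecutive joints in a column $\Z\times\{y\}$. Its chain is the detour of $z_0$ followed by the thick switches of $I$. Call $I$ \emph{broken} if $I+P_w$ contains a center. Given the joints and centers, choose all bits uniformly, subject to the condition that the chain of each segment has odd sum if and only if the segment is broken.

Draw the graph of all possible edges periodically in $\R^d$, using polygonal arcs with boundedly many pieces, each within distance $C$ of its site. Give thick edges a small radius $r_e=c(d)$ and thin edges the radius $r_e=\varrho$. We arrange that edges without a common vertex are at distance at least $4(r_e+r_{e'})$. To do so, draw the thick edges, and the first pieces of the thin edges leaving them, independently of $w$. Route the $Cw^{d-1}$ thin edges per site around these, and displace their corners at random. Since $d\geq3$, a union bound shows that this separates them, with positive probability, if $C_2$ is large. Fix one such drawing. Let $\a=\Pi\Id$ within distance $r_e$ of each edge $e$ that is present, and $\a=\Id$ elsewhere.

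\emph{Step 2. Finite range of dependence.} The field is stationary, and is a local function of the joints and the bits. We claim that the restrictions of these variables to finite sets $U,V\subseteq\Z^d$ are independent if $\dist(U,V)\geq2$.

The bits of a segment $I$ occupy the connected set $I\cup(z_0+P_{2w})$. Say that $U$ \emph{sees} $I$ if it contains this set. Given the joints and centers, the bits in $U\cup V$ are uniform subject only to the constraints of the segments seen by $U$ or by $V$. Their conditional law is thus a product. If $I+P_w$ meets $I'+P_w$, then the detour of the segment which starts later meets the other segment. So $I$ and $I'$ cannot be seen by $U$ and $V$ respectively. The two factors therefore depend on disjoint sets of centers, and the law remains a product after averaging over the centers. The first factor then depends only on the joints in $U\cup(U+e_1)$, and the second on those in $V\cup(V+e_1)$. These sets are disjoint, which proves the claim. A dilation by a fixed integer now gives (P2); it changes only constants, and we ignore it below.

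\emph{Step 3. The homogenized matrix is small.} We show that $\tr\ahom\leq C\Pi w^{-1/2}$. Let $b_w(y):=\prod_j(1-|y_j|/w)_+$, and define
\[
J(t,y):=L_1\sum_{y':\,(t,y')\text{ a center}}b_w(y-y')\,,
\qquad
\Psi(t,y):=t+\sum_{n=1}^{L_2}\Bigl(1-\frac n{L_2}\Bigr)J(t-n,y)\,.
\]
Then $\Psi(z+e_1)-\Psi(z)=J(z)+S(z)$, where $S(t,y):=1-L_2^{-1}\sum_{n=0}^{L_2-1}J(t-n,y)$. We have $\E J=1$ and $\var J\leq L_1$. By independence in $t$,
\[
\E S^2\leq L_1/L_2\qquad\text{and}\qquad\E|\Psi(z+e_j)-\Psi(z)|^2\leq CL_1L_2w^{-2}\quad(j\geq2).
\]

Define a function $G$ on the vertices as follows. In the chain of a segment $I$, take the path starting at input $0$. Let $G=\Psi(z_0)$ along its detour, and let $G$ increase by $S(z)$ across the thick switch at $z$. On the other path, use the same values plus $\sum_IJ$. This sum vanishes unless $I$ is broken, so in both cases the value at the last output $0$ is $\Psi(z_1)$. Thus $G$ varies only across thick switches. On the unconnected detour of a site $z$, let $G=\Psi(z)$. At a vertex located at the site $z$, the mean square of $G-\Psi(z)$ is at most $C\ell L_1$ if the vertex belongs to a thick switch, and at most $CL_1L_2$ if it belongs to a thin one.

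Interpolate $\Psi$ multilinearly. Extend $G$ to the $2r_e$-neighborhoods of the edges, so that it varies only along the middle of the edges of thick switches. Glue the two by a cutoff with gradient at most $C/r_e$, which has energy at most $Cr_e^{d-3}$ per edge. The resulting function differs from $x_1$ by a stationary function, so
\[
\ahom_{11}\leq C\bigl(L_1+L_1L_2w^{-2}+\Pi L_1/L_2+\ell L_1+w^{d-1}\varrho^{d-3}L_1L_2\bigr)\leq C\Pi w^{-1/2}.
\]
The last term is controlled because $d\geq4$. For $j\geq2$, repeat the gluing with $\Psi(z)=z_j$, and with $G$ constant on the switches and detours of each column. This gives $\ahom_{jj}\leq C(1+w^{d+1}\varrho^{d-3})\leq C$.

\emph{Step 4. The medium conducts well in $B_R$.} Let $\Pi^{1/2}\leq R\leq w^{1/4}\Pi^{1/2}$. This range includes $R=\Pi^{1/2+c}$, since $\Pi$ is a fixed power of $w$. Call a column \emph{intact} if, for $|t|\leq2R$, it meets no broken segment and has at most $10R/\ell$ joints. This has probability $1-o(1)$ as $w\to\infty$. So, with probability at least $\frac12$, half of the columns with $|y|\leq R/2$ are intact.

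An intact column carries a conducting path across $B_R$ with
\[
\sum_er_e^{1-d}\leq CR+C(R/\ell)w^{d-1}\varrho^{1-d}\leq CR\,,
\]
and the tubes around different paths are disjoint. Let $\Gamma$ be the union of the thick tubes of these paths inside $B_{3R/4}$, so that $|\Gamma|\geq cR^d$. The Poincar\'e inequality along each path, and then the equation, give
\[
\int_\Gamma u^2\leq\frac{CR^2}{\Pi}\int_{B_R}\nabla u\cdot\a\nabla u=\frac{CR^2}{\Pi}\int_{B_R}u\,.
\]
Now $\uhom=(R^2-|x|^2)/(2\tr\ahom)$. If $\|u-\uhom\|_{L^2(B_R)}\leq c\|\uhom\|_{L^2(B_R)}$ with $c$ small, then the last display yields $\tr\ahom\geq\Pi/C$. For large $w$ this contradicts Step 3.
\end{proof}

\end{document}
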